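# Quantifier Elimination for Complex Fewnomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that polynomial systems over $\mathbb C$ with a fixed number of terms, however degenerate, can be analyzed exactly at a cost polynomial in the *logarithm* of the degree. Boolean circuits of size polynomial in the bit size of the exponents and coefficients compute the dimension of the zero set and the exact number of isolated roots. More generally, such circuits decide any fixed first-order sentence with binary exponents, whatever its quantifiers. Earlier multivariate results of this kind assumed Zilber's conjecture, kept the coefficients bounded, and did not decide whether a root exists. Our result is unconditional, but the circuits are non-uniform.

## 1. Introduction

Sparse elimination theory tries to make the cost of solving a system reflect the monomials that actually occur in it. Bernstein's theorem [Ber75] counts the roots of a generic system by a mixed volume. Rojas's **toric generalized characteristic polynomial** [Roj97], which refines a construction of Canny [Can90], handles degenerate systems at a cost that is again governed by mixed volumes. One motivation for both constructions was quantifier elimination over algebraically closed fields, where degenerate systems cannot be avoided.

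However, a mixed volume can be exponentially larger than the input. Three trinomials in three variables with $\sigma$-bit exponents can have about $2^{3\sigma}$ roots. It is therefore natural to ask whether degenerate systems, and quantifiers, can be handled at a cost polynomial in $\sigma$. If the number of terms is unrestricted, then even detecting a common root of two univariate polynomials is NP-hard [Pla84]. We give a positive answer, in the circuit model, when the number of terms is fixed.

**Definition 1.** A **fewnomial formula** $\Theta$ is a first-order formula, with variables ranging over $\mathbb C$, whose atomic parts are of two kinds:

- polynomial equations over $\mathbb Z$ in the variables and in symbols $c_1,c_2,\dots$;
- equations $z'=z^{a_j}$, where $a_1,a_2,\dots$ are further symbols.

Substituting positive integers for the $a_j$ and complex numbers for the $c_j$ gives a constructible set $Z_\Theta(a,c)$ in the space of free variables.

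**Main Theorem.** *Fix a fewnomial formula $\Theta$ and an integer $t$. There is a constant $C$ such that the following hold for every $\sigma\ge2$.*

1. *A Boolean circuit of size at most $\sigma^C$ computes the dimension and the Euler characteristic of $Z_\Theta(a,c)$ from integer vectors $a,c$ with $\sigma$-bit entries. In particular, it decides whether this set is empty, and so decides $\Theta$ when $\Theta$ is a sentence.*

2. *A Boolean circuit of size at most $\sigma^C$ does the following for every system $F$ of Laurent polynomials over $\mathbb Z$ with $n\le t$ variables, at most $t$ terms in all, and $\sigma$-bit exponents and coefficients. It computes the number of isolated roots of $F$ in $(\mathbb C^*)^n$ and the degree of each equidimensional part of the zero set. If $F$ is $n\times n$, it also counts the isolated roots with multiplicity.*

3. *For each $a$ with $\sigma$-bit entries there is an identity*
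$$\mathbf 1[\,y\in Z_\Theta(a,c)\,]=\sum_{i\le\sigma^C}q_i\,N_i(y,c),$$
*valid for all complex $y$ and $c$. Here $q_i\in\mathbb Q$, and $N_i(y,c)\le\sigma^C$ is the number of solutions $x$ of a quantifier-free fewnomial formula in $(x,y,c)$. That formula has length at most $C$, complex constants, and $\sigma^C$-bit exponents.*

So, for a fixed number of terms, polynomial-size circuits detect excess components and test whether Bernstein's bound is attained. They also decide whether a sparse polynomial map is surjective. Applied to the face systems of $n+1$ polynomials with full-dimensional supports, they decide whether the toric resultant vanishes.

**Remark 1.** We prove membership in P/poly, not in P. Once the circuit for $\sigma$ is known it serves every input of that size, but we do not construct it in polynomial time (see Section 2.3). We do not estimate $C$, and the proof is confined to characteristic $0$. By the Karp–Lipton theorem, no fixed fewnomial sentence gives an NP-hard problem unless the polynomial hierarchy collapses.

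General quantifier elimination [CG84] takes time polynomial in the degree, hence exponential in $\sigma$. For unrestricted systems, feasibility is in AM under the generalized Riemann hypothesis [Koi96] and in the counting hierarchy unconditionally [AGS26].

The closest results to ours are by Filaseta, Granville and Schinzel [FGS08] and by Amoroso, Leroux and Sombra [ALS15]. For polynomials with boundedly many terms and *bounded height*, they detect common roots in one variable by a uniform algorithm that is quasi-linear in $\sigma$. In several variables, [ALS15] assumes an effective form of Zilber's conjecture and decomposes the zero set into well-determined pieces. It leaves open the problem of deciding which pieces are empty. An effective Zilber–Pink theorem has recently been announced [OAI26], and we do not use it. The conjecture used in [ALS15] concerns one variety at a time, so it gives no complexity bound when the coefficients are part of the input.

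**Remark 2.** Several ideas below are borrowed.

- Passing to logarithms and combining point counting with Ax's theorem is the strategy of Pila and Zannier [PZ08].
- Our quantitative input is the work of Binyamini, Novikov and Zak on Wilkie's conjecture [BNZ24]. Lemma 1 adapts the interpolation argument of [BP89, PW06, BNZ24].
- Our maximal flats are a variant of the optimal subvarieties of [HP16].
- The induction in Proposition 3 is modeled on the predimension in Zilber's theory of raising to powers [Zil03].

Section 3 shows how circuits can compute with definable sets. Section 4 treats formulas without quantifiers, and Section 5 removes the quantifiers. We begin with some examples.

## 2. Examples

### 2.1. Two Binomials

Let $a,b>0$, and write a root of $x^a-1=x^b-1=0$ as $e^{2\pi i\varphi}$ with $0\le\varphi<1$. The roots correspond to the integer points on the segment $\{(a\varphi,b\varphi)\}$. There may be exponentially many, but their number is the lattice length $\gcd(a,b)$ of the segment. Formula (2) of Section 4 extends this: every root count is a sum of polynomially many signed lattice volumes.

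### 2.2. A $2\times2$ System That Loses Roots

Let $F=(x^a-1+y,\ x^b-1+cy)$ with $0<a<b$ and $c\ne0$. The mixed volume is $b$. Eliminating $y$ leaves $x^b-cx^a+c-1=0$, subject to $x\ne0$ and $x^a\ne1$. So the number of roots in $(\mathbb C^*)^2$, with multiplicity, is
$$b-\gcd(a,b)-\mathbf 1[c=b/a]\gcd(a,b)-\mathbf 1[c=1]\,a.$$
For $b=2a$ and $c=2$ this is $0$. Thus even the existence of a root can depend on an exact cancellation between exponentially large terms.

### 2.3. Sporadic Solutions

Consider the sentence
$$\exists z\quad z^{a_1}(1-z)^{a_2}=c_1^{a_3}+c_2^{a_4}+c_3^{a_5}\ \ \wedge\ \ z^{a_6}(1+z)^{a_7}=c_4^{a_8}+c_5^{a_9}+c_6^{a_{10}}.$$
It is overdetermined, but it might hold by arithmetic accident, with a $z$ too large to write down. We know no way to exclude such accidents or to find them quickly. Lemma 1 shows that they can be stored in polynomially many bits. This is why our circuits are non-uniform.

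## 3. Computing with Definable Sets

Call a set **definable** if it is definable in the real field expanded by $\exp$ and $\sin|_{[0,2\pi]}$. This structure is o-minimal [DM94]. So we have cell decomposition, uniform finiteness and definable choice, and both dimension and Euler characteristic are definable in families [Dri98]. The Euler characteristic $\chi$ is additive, and on complex constructible sets it is the usual one.

Our estimates come from the smaller class of restricted sub-Pfaffian sets. It is filtered by classes $\Omega_{\mathcal F,D}$ of **format** $\mathcal F$ and **degree** $D$. In the following facts, the implied bounds depend on $\mathcal F$ but not on any real constants.

**(P1)** [BV22; BNZ24, §§2–3] A real algebraic hypersurface of degree $D$, in boundedly many variables, has bounded format and degree $D$. Finite unions, finite intersections, and first-order formulas of bounded length keep the format bounded and the degree polynomial in the sum of the given degrees. Any finite collection of sets has a compatible cell decomposition into polynomially many cells of this kind. Derivatives of order at most $r$ have bounded format and degree polynomial in $D$ and $r$.

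**(P2)** [BNZ24, §1.2] Let $X\subseteq[0,1]^n$ lie in $\Omega_{\mathcal F,D}$. There are $\mathrm{poly}(D,r,|\log\varepsilon|)$ maps $(0,1)^{\dim X}\to X$ of class $C^r$, with all derivatives of order at most $r$ bounded by $1$, whose images come within $\varepsilon$ of every point of $X$ in the sup norm.

**(P3)** Every definable set $X$ is an increasing union of sets from a single class $\Omega_{\mathcal F,D}$.

To see (P3), note that the restricted sub-Pfaffian structure is polynomially bounded and defines $\exp|_{[0,1]}$. By the model completeness theorem of [DS00, Theorem B], we can write $X=\{x:\exists u\ (x,u,\exp u)\in X'\}$ with $X'$ restricted sub-Pfaffian. Now confine $u$ to larger and larger cubes, as in [BNZ24, Corollary 1].

A rational point has **size** at most $h$ if its numerators and denominators are at most $2^h$ in absolute value. We use freely that, in a fixed number of variables, real quantifier elimination and cylindrical algebraic decomposition take polynomial time and produce polynomials of polynomially bounded degree [BPR06].

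**Lemma 1.** *Let $X\subseteq\mathbb R^n$ lie in $\Omega_{\mathcal F,D}$ and let $h\ge1$ be an integer. There is a semialgebraic set $S\subseteq X$ that contains every rational point of $X$ of size at most $h$ and is given by a quantifier-free formula over $\mathbb Z$ of bit length $\mathrm{poly}(D,h)$.*

*Proof.* We use induction on $n$, the case $n=0$ being trivial. After truncating $X$, rescaling, and replacing $h$ by $2h+1$, we may assume $X\subseteq[0,1]^n$. Put
$$\delta=4(10n^2h)^{n-1},\qquad s=5n^2\delta h,\qquad L=(\delta+1)^n,$$
so that $4(2s)^{n-1}\le L\le2^{n\delta}$. The boundary $\partial X$ has dimension less than $n$. Apply (P2) to it with $r=2s$ and $\varepsilon=2^{-2s}$, and let $\phi$ be one of the resulting maps.

Compose $\phi$ with any of the $L$ monomials of degree at most $\delta$ in each variable. By Leibniz's rule, the derivatives of order $j\le2s$ of the composite are at most $(n\delta)^j$. So its Taylor coefficients at the center of the cube are at most $e^{n^2\delta}$. Its remainder of order $2s$ is at most $(n^2\delta/2)^{2s}/(2s)!\le2^{-2s}$.

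There are more than $2^{sL}$ combinations of these monomials with coefficients in $\{0,\dots,2^s\}$. Composed with $\phi$, each has at most $(2s)^{n-1}$ Taylor coefficients of order below $2s$, all of absolute value at most $2^{2s}$. These coefficient vectors fall into at most $2^{4s(2s)^{n-1}}\le2^{sL}$ boxes of side $2^{-s}$. Subtracting two combinations in the same box gives a nonzero integer polynomial $Q_\phi$ with coefficients at most $2^s$. At points of $[0,1]^n$ within $\varepsilon$ of the image of $\phi$,
$$|Q_\phi|\le(2+n\delta)L\,2^{-s}<\eta:=2^{-n\delta h}.$$

Take a cylindrical algebraic decomposition of $[0,1]^n$ adapted to all the $Q_\phi$ and $Q_\phi\pm\eta$. A cell on which every $|Q_\phi|\ge\eta$ misses $\partial X$, so it lies inside $X$ or outside $X$. Put those that lie inside into $S$.

At a rational point of size at most $h$, the inequality $|Q_\phi|<\eta$ forces $Q_\phi=0$. So the remaining rational points lie in cells $K$ of dimension less than $n$. Each such cell has an injective coordinate projection $p$ to $\mathbb R^{\dim K}$. By (P1) and induction we obtain a set $S_K\subseteq p(X\cap K)$, and we add $K\cap p^{-1}(S_K)$ to $S$. The recursion has depth at most $n$, and each level costs a polynomial factor. ∎

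**Lemma 2.** *Let $X_{\tau,q}\subseteq\mathbb R^n$ be a definable family. For every real vector $\tau$ and every $h$ there are circuits of size $\mathrm{poly}(h)$, with the bound independent of $\tau$, which take a rational $q$ of size at most $h$ and do the following:*

(a) *decide whether a given rational point of size at most $h$ lies in $X_{\tau,q}$;*

(b) *list all such points, if $X_{\tau,q}$ contains no infinite semialgebraic set;*

(c) *compute the volume of $X_{\tau,q}$ to within $2^{-h}$, if $X_{\tau,q}\subseteq[0,1]^n$.*

*Proof.* Only finitely many $q$ and finitely many rational points matter. By (P3) we may therefore shrink the family to one in a fixed class $\Omega_{\mathcal F,D}$, losing none of these points and arbitrarily little volume. Fix $\tau$ and apply Lemma 1 to the total space. This gives (a). In (b) the fiber $S_q$ is finite, so its rational points can be found in polynomial time.

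For (c) we prove the following claim. *Let $f:\mathbb R^l\times[0,1]\to[0,1]$ lie in $\Omega_{\mathcal F,D}$. Then $\int_0^1f(q,x)\,dx$ is within $2^{2-r}$ of a sum of $\mathrm{poly}(D,r)$ functions $\mathbb R^l\to[0,1]$, each of bounded format and degree $\mathrm{poly}(D,r)$.*

Take a cell decomposition compatible with the domains and signs of $\partial_x^jf$ for $j\le r+1$. Cells of $\mathbb R^l$ that are not open are handled by induction on $l$. Over an open cell, consider a band $\alpha(q)<x<\beta(q)$ and rescale it to $(0,1)$. We get a function $g:(0,1)\to[0,1]$ whose derivatives of order at most $r+1$ have constant signs.

For $j\le r$ and $\lambda>0$ we have $|g^{(j)}|\le\lambda^{-j}$ on $(j\lambda,1-j\lambda)$. Indeed, $|g^{(j)}|$ is monotone, so $\lambda|g^{(j)}(x)|$ is at most the variation of $g^{(j-1)}$ on $[x-\lambda,x]$ or on $[x,x+\lambda]$. By induction, that variation is at most $\lambda^{1-j}$.

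Split $[2^{-r},1-2^{-r}]$ into $O(r)$ intervals, each of length at most a third of its distance from $\{0,1\}$. On each interval, $g$ is within $(e/6)^r\le2^{-r}$ of its Taylor polynomial of degree $r-1$ at the midpoint. Gauss quadrature with $r$ nodes on each interval therefore gives $\int_0^1g$ to within $2^{2-r}$. The nodes $x_i$ and the positive weights $w_i$ do not depend on $q$. The functions $w_i(\beta-\alpha)f(q,\alpha+x_i(\beta-\alpha))$, extended by zero, prove the claim.

Apply the claim $n$ times, starting from the indicator function of the family. At each stage choose $r$ large enough to absorb the number of summands. Finally, evaluate each summand by binary search, using Lemma 1 for the region under its graph. ∎

**Conventions.** From now on $\Theta$ and $t$ are fixed, and **bounded** means bounded in terms of them. **Polynomial** means $\sigma^{O(1)}$, and a rational number is **small** if its size is polynomial. **Efficiently** means in polynomial time with polynomially many bits of advice that depend only on $\sigma$. This is equivalent to having polynomial-size circuits.

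Our algorithms refer to real and complex numbers by **names**. A name is a pair $(\Lambda,q)$, where $\Lambda$ comes from a fixed finite list of definable maps and $q$ is a small rational vector of bounded length. It denotes $\Lambda(\tau,q)$, where $\tau$ is a real vector of bounded length that depends only on $\sigma$. Every number will be produced from boundedly many earlier ones, in a bounded number of rounds, so a finite list of maps suffices. By Lemma 2 we can efficiently test fixed definable conditions on named numbers, and we can use (b) and (c) with named parameters. By definable choice we can name a witness to a true existential condition.

A complex constructible set is **bounded** if it is given by boundedly many polynomials of bounded degree with named coefficients. The usual operations on such sets have output of bounded complexity, by Noetherian induction on the space of coefficients. These include projection, closure, decomposition into components, stratification by rank, and resolution of singularities. The correctness of the output is a first-order condition, so the output can be named.

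We can also name a general point of an irreducible bounded variety, by cutting it with a linear space whose coefficients are new coordinates of $\tau$. For a given $\sigma$, only finitely many varieties occur in each round, each with finitely many proper subvarieties to avoid. So one choice of the new coordinates serves for all of them.

## 4. Counting Without Quantifiers

Let $G=(\mathbb C^*)^m$ and let $B$ be a small $N\times m$ integer matrix, with $m$ and $N$ bounded. Put
$$\pi(x)=x^B,\qquad H=\ker\pi,\qquad T=\pi(G)\cong G/H.$$
All our subgroups are given in this way. Write $\mathbf e(k)=(e^{2\pi ik_1},\dots,e^{2\pi ik_N})$, and let $\operatorname{Log}$ be the coordinatewise logarithm with arguments in $[0,2\pi)$.

**Proposition 1.** *For bounded $W\subseteq G$, the number $\chi(W\cap H)$ can be computed efficiently.*

Recall that *Nash* means real analytic and semialgebraic. We need one transcendence result and one definition.

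**Ax–Lindemann Theorem** [Ax71]. *If $g_1,\dots,g_p$ are Nash functions on a connected Nash manifold, linearly independent over $\mathbb Q$ modulo constants, then the functions $e^{2\pi ig_j}$ are algebraically independent over $\mathbb C$.*

**Definition 2.** A compactly supported function $\Psi:\mathbb R^N\to\mathbb Z$ has **frequency** $\Delta$ if there is a finite set $\mathcal P$ of real trigonometric polynomials
$$\sum_{b\in\mathbb Z^N,\ |b|_\infty\le\Delta}\gamma_b\,e^{2\pi i\,b\cdot k}$$
such that $\Psi$ is constant along every path on which all members of $\mathcal P$ have constant sign. An affine subspace $A$ is **loaded** by $\Psi$ if $\Psi\ne0$ on a nonempty open subset of $A$.

Such a $\Psi$, restricted to any $A$, is locally constant on an open subset of full measure. So $A$ is unloaded exactly when $\Psi=0$ almost everywhere on $A$.

**Lemma 3.** *Suppose $\Psi$ has frequency $\Delta$.*

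(a) *Every connected Nash manifold $Z\subseteq\{\Psi\ne0\}$ lies in a loaded subspace whose direction is cut out by integer vectors of sup norm at most $2\Delta$.*

(b) *For $u\in\mathbb R^N$, the limit $L_u\Psi(k)=\lim_{\varepsilon\to0^+}\Psi(k+\varepsilon u)$ exists and has frequency $\Delta$. If $L_u\Psi$ loads $A$, then $\Psi$ loads $A+\mathbb Ru$.*

*Proof.* (a) Choose $k_0\in Z$ at which each member of $\mathcal P$ is nonzero, unless that member vanishes on all of $Z$. Let $A\supseteq Z$ be defined by the equations $b\cdot k=b\cdot k_0$, for those $b\in\mathbb Z^N$ with $|b|_\infty\le2\Delta$ and $b\cdot k$ constant on $Z$.

Suppose $P\in\mathcal P$ vanishes on $Z$. Group its terms, placing $b$ and $b'$ together when $(b-b')\cdot k$ is constant on $Z$. On $A$, each group is a constant times a single exponential. By Ax–Lindemann these exponentials are linearly independent on $Z$. So the constants are zero and $P$ vanishes on $A$. Hence all signs are constant near $k_0$ in $A$, and $A$ is loaded.

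(b) Let $\mathcal P'$ consist of the derivatives $\partial_u^jP$ with $P\in\mathcal P$ and $0\le j<(2\Delta+1)^N$. If all these derivatives of $P$ vanish at $k$, then $P$ vanishes on $k+\mathbb Ru$, by Vandermonde's determinant. Otherwise the first nonzero one gives the sign of $P(k+\varepsilon u)$ for small $\varepsilon>0$.

Let $K$ be a compact path-connected set on which $\mathcal P'$ has constant signs. By Taylor's formula and compactness, $\mathcal P$ has constant signs on $K+(0,\varepsilon_0)u$ for some $\varepsilon_0>0$. So $\Psi$ is constant there. Taking $K$ to be a path proves the first assertion. Taking $K$ to be a suitable small ball in $A$ proves the second. ∎

For a linear subspace $U$ with reduced echelon basis $u_1,\dots,u_r$, put $L_U=L_{u_1}\cdots L_{u_r}$. If $L_U\Psi$ loads $A$, then $\Psi$ loads $A+U$. Also, $L_U\Psi=\Psi$ almost everywhere on each translate of $U$.

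*Proof of Proposition 1.* For $k\in\mathbb R^N$ define
$$\Phi(k)=\chi\{x\in W: B\operatorname{Log}x=2\pi ik\}.$$
This function is definable in $k$, $B$ and the coefficients of $W$, and it takes boundedly many values. It vanishes outside $[-R,R]^N$, where $R=2+m\max|B_{ij}|$. By additivity,
$$\sum_{\kappa\in\mathbb Z^N}\Phi(k+\kappa)=f(\mathbf e(k)),\qquad\text{where } f(\omega)=\chi(W\cap\pi^{-1}(\omega)).$$
The function $f$ is constructible on $(\mathbb C^*)^N$, and we want $f(1)$.

*Step 1: $\Phi$ has frequency $\Delta=R^{O(1)}$.* In the real coordinates of $(\omega,x)$, take a cylindrical algebraic decomposition adapted to the set $\{x\in W,\ x^B=\omega\}$ and to the signs of $\operatorname{Re}x_j$ and $\operatorname{Im}x_j$. Its cells in $\omega$-space are described by polynomials of degree $R^{O(1)}$. Substituting $\omega=\mathbf e(k)$ in them gives $\mathcal P$.

Along a path with constant signs, $\mathbf e(k)$ stays in one cell. On each cell of our set above it, $\operatorname{Log}$ is continuous. So the integer vector $B\operatorname{Log}x/2\pi i-k$ is constant on that cell along the path. The cell contributes to $\Phi(k)$ exactly when this vector is zero, and the dimension of its fiber does not change. Hence $\Phi$ is constant along the path.

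*Step 2: sums become integrals.* Call $\Psi$ *admissible* if it has frequency $\Delta$ and $\sum_\kappa\Psi(k+\kappa)=g(\mathbf e(k))$ for some constructible function $g$. For $u\in\mathbb Z^N$, the function $L_u\Psi$ is again admissible: replace $g(\omega)$ by the generic value of $z\mapsto g(\omega z^u)$. This new function is invariant under multiplication by $z^u$, and it keeps every invariance of $g$.

So if $U$ is rational, then $L_U\Psi$ is admissible and $\sum_\kappa L_U\Psi(k+\kappa)$ is constant for $k\in U$. Averaging over $U/(U\cap\mathbb Z^N)$ gives
$$\sum_{\kappa\in\mathbb Z^N}L_U\Psi(\kappa)=\sum_A\int_A\Psi\,d\mu_A.\tag{1}$$
Here $A$ runs over the translates of $U$ that contain an integer point, and $\mu_A$ is normalized so that $U\cap\mathbb Z^N$ has covolume $1$.

*Step 3: removing loaded subspaces.* We construct admissible functions $\Psi_N=\Phi,\Psi_{N-1},\dots,\Psi_{-1}$ such that $\Psi_r$ loads no subspace of dimension greater than $r$. Given $\Psi_r$, let $\mathcal U_r$ be the set of directions of the $r$-dimensional subspaces it loads. By Lemma 3(a) and maximality, each of these is cut out by integer vectors of norm at most $2\Delta$. So $\mathcal U_r$ is a finite set of rational subspaces. Put
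$$\Psi_{r-1}=\Psi_r-\sum_{U\in\mathcal U_r}L_U\Psi_r.$$

Suppose $\dim A\ge r$. If $L_U\Psi_r$ loads $A$, then $\Psi_r$ loads $A+U$, so $A$ is a translate of $U$. Thus either all terms on the right vanish almost everywhere on $A$, or $A$ is a translate of some $U\in\mathcal U_r$. In the second case, $\Psi_r$ and $L_U\Psi_r$ cancel almost everywhere on $A$, and the other terms vanish almost everywhere. So $\Psi_{r-1}$ does not load $A$.

In particular $\Psi_{-1}=0$, and (1) gives
$$\chi(W\cap H)=\sum_{r=0}^N\ \sum_A\int_A\Psi_r\,d\mu_A,\tag{2}$$
where $A$ runs over the $r$-dimensional subspaces that are loaded by $\Psi_r$ and contain an integer point.

Inductively, $\mathcal U_r$ is a finite member of a definable family, so its size is bounded. Therefore $\Psi_{r-1}$ is also definable in $k$, $B$ and the coefficients of $W$, and it takes boundedly many values. (For real parameters at which $\mathcal U_r$ is infinite, set $\Psi_{r-1}=0$.)

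*Step 4: evaluating (2).* Fix $r$ and a set $I$ of $r$ coordinates, with complement $J$. Let $X$ be the definable set of pairs $(M,\beta)$ such that $\Psi_r$ loads the subspace $k_J=Mk_I+\beta$. Only finitely many $M$ occur.

If $X$ contained an infinite semialgebraic set, it would contain an embedded Nash arc $\beta(s)$ with $M$ fixed. The set of $(s,k_I)$ with $\Psi_r(k_I,Mk_I+\beta(s))\ne0$ would then have dimension $r+1$, so it would contain an open box. The image of this box is an $(r+1)$-dimensional Nash manifold on which $\Psi_r\ne0$. Lemma 3(a) shows that this is impossible.

Each $A$ in (2) has a direction cut out by small vectors, contains an integer point, and meets $[-R,R]^N$. So its pair $(M,\beta)$ is rational and small. Lemma 2(b) lists all such pairs. Integer linear algebra then discards repetitions and subspaces with no integer point, and computes the normalization of $\mu_A$. After rescaling, Lemma 2(c) approximates the volumes of the level sets of $\Psi_r$ on $A$. We obtain the integer (2) to within $1/3$, and round. ∎

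## 5. Toric Geometry and the Proof of the Main Theorem

Let $Y=(\mathbb C^*)^l$. For constructible $W\subseteq Y\times G$, put
$$X(W)=W\cap(Y\times H),\qquad [W,H](y)=\chi(W_y\cap H).$$

**Definition 3.** An **expansion** of a function on $Y$ is an expression for it as a sum $\sum_jq_j[W_j,H_j]$ with polynomially many terms, small rational $q_j$ and bounded $W_j\subseteq Y\times G_j$, in which only boundedly many distinct pairs $(G_j,H_j)$ occur.

Expansions can be added, and they can be multiplied by taking fiber products over $Y$. They can be integrated with respect to $\chi$ along a coordinate of $Y$, by moving that coordinate into $G_j$ and $H_j$. To handle quantifiers, we must also apply nonlinear operations, such as a test for zero. This is the goal of the present section.

### 5.1. Flats

A *coset* will mean a coset of a subtorus. A *component* of a constructible set will mean an irreducible component of its closure. When a subtorus $S\subseteq G$ comes from a fixed finite list, we identify $G/S$ with a standard torus and compute equations for $HS/S$ by integer linear algebra.

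**Weak Zilber–Pink Theorem** [Zil02; BMZ07; Kir09, Theorem 4.6]. *For every algebraic family of subvarieties of a torus $S$, there is a finite set of proper subtori with the following property. If $V$ is in the family, $K$ is a coset, and $A$ is a component of $V\cap K$ with $\dim A>\dim V+\dim K-\dim S$, then $A$ lies in a coset of one of these subtori.*

**Definition 4.** A **flat** of a constructible set $W\subseteq G$ is an irreducible closed set $A\subseteq G$ such that $W\cap A$ is dense in $A$ and $\overline{\pi(A)}$ is a coset. A set $W\subseteq Y\times G$ is **free** for $H$ if no fiber $W_y$ has a flat of positive dimension.

Every point is a flat, so every point lies in a maximal flat. If $W$ is free, then $W\to Y\times T$ has finite fibers.

**Lemma 4.** *Let $W\subseteq Y\times G$ be bounded. There is a finite list of subtori, depending only on the bounds for $W$, such that every maximal flat $A$ of a fiber $W_y$ is a component of some $W_y\cap\gamma S$, with $S$ in the list and $\pi(A)$ dense in $\pi(\gamma S)$. For each $S$, the set $\Gamma_S\subseteq Y\times G/S$ of pairs $(y,\gamma)$ that arise in this way is bounded, and it is free for $HS/S$.*

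*Proof.* Let $A$ be a flat of $W_y$ with $A\subseteq\gamma S$, where initially $S=G$. Let $A'\supseteq A$ be a component of $W_y\cap\gamma S$. If $\pi(A')$ is dense in $\pi(\gamma S)$, then $A'$ is a flat of the required form.

Otherwise, let $K$ be the component of $\gamma S\cap\pi^{-1}(\overline{\pi(A)})$ containing $A$. It is a coset of dimension $\dim S-\dim\pi(S)+\dim\pi(A)$. Through a general point of $A$, the fiber of $\pi|_{A'}$ has a component of dimension greater than $\dim A'-\dim\pi(S)$. This component lies in a component $A_1$ of $A'\cap K$. Since the point is general, $A_1$ contains $A$ and
$$\dim A_1>\dim\pi(A)+\dim A'-\dim\pi(S)=\dim A'+\dim K-\dim S.$$
By weak Zilber–Pink, $A$ lies in a coset of a smaller subtorus from a finite list. Repeating this argument proves the first assertion.

The density of $\pi(A)$ is a rank condition, algebraic in the entries of $B$. Maximality need only be tested against components of the same form. So $\Gamma_S$ is bounded.

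Suppose $E$ is a flat of $(\Gamma_S)_y$ of positive dimension. For each $\gamma\in E\cap(\Gamma_S)_y$ choose a maximal flat $A_\gamma$ that witnesses it. Some component $A^+$ of the closure of $\bigcup_\gamma(A_\gamma\cap W_y)$ contains $A_\gamma$ for a set of $\gamma$ that is dense in $E$. Then $\overline{\pi(A^+)}$ is the full preimage in $T$ of the coset of $T/\pi(S)$ dominated by $E$. So $A^+$ is a flat that properly contains a maximal flat, a contradiction. ∎

**Lemma 5.** *If $\Gamma\subseteq G$ is bounded and free for $H$, then $\Gamma\cap H$ has polynomially many points, and they can be named efficiently. The bound on their number holds for arbitrary complex coefficients of $\Gamma$.*

*Proof.* Consider the definable set of $k\in\mathbb R^N$ such that $B\operatorname{Log}x=2\pi ik$ for some $x\in\Gamma$. Suppose it contained a Nash arc. By Ax–Lindemann, the image of the arc under $\mathbf e$ would be Zariski dense in a coset $K$ of positive dimension. Some component of $\Gamma\cap\pi^{-1}(K)$ would dominate $K$, contrary to freeness.

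So Lemma 2(b) lists the integer points $k$ of this set, all of which are small. Each $k$ comes from finitely many $x$, hence from boundedly many, and we name these. The last assertion holds because Lemma 2 is uniform in $\tau$. ∎

### 5.2. Reduction to Free Sets

We now let the coset of $H$ vary. A **piece** is a pair $(S,W)$, where $S\subseteq G$ is a subtorus from a fixed finite list and $W\subseteq Y\times G/S$ is bounded. It defines a constructible function on $Y\times T$:
$$\langle S,W\rangle(y,\theta)=\chi\{x\in W_y:\pi(x)\equiv\theta \bmod \pi(S)\}.$$
Its **shadow** is the closure of the set of $(y,\theta)$ for which the set in braces is nonempty. The piece is free if $W$ is free for $HS/S$.

**Lemma 6.** *Given boundedly many pieces, one can efficiently find boundedly many free pieces $(S,\Gamma)$, each with $\Gamma$ irreducible, with the following property. For every linear combination $f$ of the functions of the given pieces, every component of $\{f\ne0\}$ is the shadow of one of the new pieces.*

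*Proof.* By Lemma 4, applied in $G/S$, the shadow of any piece is a union of shadows of boundedly many irreducible free pieces. So it suffices to find arbitrary pieces with the stated property.

By additivity, assume that each given $W$ is smooth, irreducible and locally closed. Choose a smooth $\overline W$, proper over $Y$, in which $W$ is the complement of a simple normal crossings divisor. Let $W_\lambda$ run over the connected strata of $\overline W$ determined by this divisor.

The orders of the coordinates of $G/S$ along a component of the divisor define a one-parameter subgroup. Let $S_\lambda/S$ be generated by the subgroups belonging to the components that contain $W_\lambda$. The orders are bounded, so $S_\lambda$ comes from a finite list. The map $W\to Y\times G/S_\lambda$ extends across $W_\lambda$.

Partition $W_\lambda$ into smooth irreducible sets $\Sigma$ on which the induced map to $Y\times T/\pi(S_\lambda)$ has constant rank. Our pieces are the pairs $(S_\lambda,\text{image of }\Sigma)$, together with $(G,Y)$, whose shadow is all of $Y\times T$.

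For a constructible function $\alpha$ and a holomorphic function $h$ with $h(p)=0$, let $\varphi_h\alpha(p)$ be $\alpha(p)$ minus the Euler integral of $\alpha$ over the Milnor fiber of $h$ at $p$. This vanishing cycle operation commutes with proper pushforward [Dim04, §4.2].

Let $Z\ne Y\times T$ be a component of $\{f\ne0\}$. Let $p$ be a general point of $Z$, and let $\xi\ne0$ be conormal to $Z$ at $p$. Choose $h$ vanishing on $Z$ near $p$, with $dh(p)=\xi$. Its Milnor fiber misses the support of $f$, so $\varphi_hf(p)=f(p)\ne0$. Hence $\varphi_h\langle S,W\rangle(p)\ne0$ for one of the given pieces.

Now $\langle S,W\rangle$ is the pushforward, under the proper map $\rho:\overline W\times T\to Y\times T$, of the indicator function of
$$I=\{((y,x),\theta)\in W\times T:\pi(x)\equiv\theta\bmod\pi(S)\}.$$
So $\varphi_{h\circ\rho}\mathbf 1_I\ne0$ at some point $(w,\theta)\in\overline I$ above $p$. Every holomorphic vector field whose flow preserves $I$ must annihilate $h\circ\rho$ at this point. Otherwise its flow would make $I$ locally a product, with $h\circ\rho$ as a coordinate, and the vanishing cycle would be zero.

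Let $v$ be a vector field near $w$ that is tangent to the divisor. Then $v(\log x)$ is holomorphic. For any holomorphic lift $\zeta$ of $d\pi(v(\log x))$ to $\operatorname{Lie}T$, the flow of $(v,\zeta)$ preserves $I$. Say $w\in\Sigma\subseteq W_\lambda$, and let the $z_i$ be local equations of the components of the divisor.

Taking $v=0$ and $v=z_i\,\partial/\partial z_i$ shows that $\xi$ annihilates $\operatorname{Lie}\pi(S_\lambda)$. So $\xi$ descends to $Y\times T/\pi(S_\lambda)$, where $p$ and $w$ have the same image. Taking $v$ along $W_\lambda$ shows that $\xi$ annihilates the image of the tangent space of $\Sigma$ at $w$. The rank is constant on $\Sigma$, so $(p,\xi)$ lies in the conormal variety of the shadow belonging to $\Sigma$.

Thus the conormal variety of $Z$ lies in a finite union of conormal varieties of irreducible shadows. All these conormal varieties are irreducible of dimension $\dim(Y\times T)$. So $Z$ is one of the shadows. ∎

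**Proposition 2.** *For bounded $W\subseteq Y\times G$, one can efficiently write*
$$[W,H]=\sum_iq_i\,[\Gamma_i,HS_i/S_i],$$
*with boundedly many free pieces $(S_i,\Gamma_i)$ and small rational $q_i$.*

*Proof.* Start with $f=\langle\{1\},W\rangle$ and $r=\dim(Y\times T)$. Suppose $f$ is a combination of boundedly many pieces and its support has dimension at most $r$. Apply Lemma 6, and run through those new pieces $(S,\Gamma)$ whose shadow has dimension $r$.

For each one, name a general point $(y,g)$ of the preimage of $\Gamma$ in $Y\times G$. Then $p=(y,\pi(g))$ is general in the shadow. After translating by $g^{-1}$, Proposition 1 computes $f(p)$ and $\langle S,\Gamma\rangle(p)$. The second number is positive, since it counts a nonempty finite set. Subtract from $f$ the multiple of $\langle S,\Gamma\rangle$ that makes it vanish at $p$. This does not change the generic value of $f$ on any other irreducible variety of dimension $r$.

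At the end of this pass, the support of $f$ has dimension less than $r$. After boundedly many passes, $f=0$. Now set $\theta=1$. ∎

### 5.3. Nonlinear Functions of Root Counts

**Definition 5.** A **carrier** is a bounded, smooth, irreducible, locally closed set $V\subseteq Y\times G$ such that $V\to Y\times T$ has finite fibers and $\pi$ maps $V$ submersively to a subtorus $T_V$. We require that $T_V=\pi(S)$ for some $S$ from a fixed finite list. Put $\delta(V)=\dim V-\dim T_V$. The **rank** of $V$ is the pair $(\delta(V),\dim V)$, ordered lexicographically.

**Lemma 7.** *If $W\subseteq Y\times G$ is bounded and $W\to Y\times T$ has finite fibers, then $X(W)$ can be efficiently covered by polynomially many carriers contained in $W$.*

*Proof.* Apply Lemma 4 in the torus $Y\times G$, with the subgroup $Y\times H$ and no parameters. A point of $X(W)$ lies in a maximal flat $A\subseteq\gamma S$, and $\gamma$ belongs both to $\Gamma_S$ and to the image of $Y\times H$. Lemma 5 names all such $\gamma$.

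For each of them, take every component $A$ of $W\cap\gamma S$ that dominates $\pi(\gamma S)=\pi(S)$. By generic smoothness, $A$ has a dense open subset $V\subseteq W$ that is a carrier. Treat $(W\cap A)\setminus V$ by induction on dimension. ∎

**Proposition 3.** *Let $f=(f_1,\dots,f_s)$ be a bounded number of functions given by expansions, and let $g:\mathbb Q^s\to\mathbb Q$ be computable in polynomial time. Then an expansion of $g\circ f$ can be found efficiently.*

*Proof.* We prove a more general statement by induction on rank. Suppose we are given polynomially many carriers $V$, involving boundedly many subgroups. Let $Y'$ be the union of the projections to $Y$ of the sets $X(V)$. We will expand $\mathbf 1_{Y'}\cdot g(f)$. The proposition is the case $V=Y$ with $G$ trivial.

Let $\nu(y)$ be the total number of points above $y$ in the sets $X(V)$. This function has an expansion, and $Y'=\{\nu>0\}$. By Proposition 2, we may write $\nu$ and all the $f_i$ as combinations of functions $[\Gamma_j,H_j]$ with $\Gamma_j$ free.

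Fix one carrier $V$, with subgroup $H$. For each $j$, use Lemma 7 to cover $X(V\times_Y\Gamma_j)$ by carriers $V'$ for the subgroup $H\times H_j$.

*Step 1: the rank does not increase.* Let $V_0$ be the closure of the image of $V'$ in $V$, and let $T_0\subseteq T_V$ be the image of $T_{V'}$. The fibers of $V'\to T_{V'}$ map with finite fibers into those of $V_0\to T_0$. Hence
$$\delta(V')\le\dim V_0-\dim T_0\le\delta(V).$$

Suppose $\delta(V')=\delta(V)$. Then a component $E$ of a general fiber of $V'\to V_0$ has dimension $\dim T_{V'}-\dim T_0$. It maps with finite fibers into a fiber of $T_{V'}\to T_0$, which is a finite union of cosets of that same dimension. So $E$ gives a flat in a fiber of $\Gamma_j$, and freeness forces $\dim E=0$.

Therefore $\operatorname{rank}V'\le\operatorname{rank}V$. If equality holds, call $V'$ a *top* carrier. In that case $V'\to V$ is dominant and generically finite, and $T_{V'}\to T_V$ is an isogeny.

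*Step 2: an exceptional set of lower rank.* For each top carrier, choose a dense open subset of $V$ over which it is finite and étale. For each pair of top carriers with the same $j$, choose a dense open subset over which they coincide or are disjoint. Of carriers that coincide, keep only one. Let $V^\circ$ be the intersection of all these open sets.

The complement of each chosen open set is bounded and has dimension less than $\dim V$. Apply Lemma 7 to it. The resulting carriers lie in $V$, so their rank is lower than that of $V$. Collect these carriers, together with all the $V'$ that are not top, for all $V$. Let $Y''$ be the union of the projections of their sets $X(\cdot)$.

For $w\in X(V)$, let $u_{V'}(w)$ be the number of points of $X(V')$ above $w$. If $w$ lies above a point $y\notin Y''$, then $w\in V^\circ$ and
$$[\Gamma_j,H_j](y)=\sum_{V'}u_{V'}(w),\tag{3}$$
where the sum runs over the top carriers kept for $j$.

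*Step 3: the counts have few joint values.* The *type* of a top carrier is the triple $(G_j,H_j,T_{V'})$. There are boundedly many types. Fix one, with torus $T'$, and consider the finite unramified covering
$$\widehat V=V^\circ\times_{T_V}T'\longrightarrow V^\circ.$$
Over $V^\circ$, a top carrier $V'$ of this type is a connected covering that maps to $\widehat V$. It therefore covers a single connected component of $\widehat V$, with some constant degree $m_{V'}$.

For $w\in X(V)\cap V^\circ$, it follows that $\iota_{V'}(w)=u_{V'}(w)/m_{V'}$ equals $1$ if $(w,1)$ lies in that component, and equals $0$ otherwise. So two functions $\iota_{V'}$ of the same type are equal if they belong to the same component. If they belong to different components, their supports are disjoint.

These data can be computed. Name a general point of $V'$, and let $V''$ be a top carrier of the same type. Proposition 1 counts the points of $V''$ that have the same images in $V$ and in $T'$ as our point. The count is nonzero exactly when the two components agree, and for $V''=V'$ it equals $m_{V'}$.

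*Step 4: assembling the expansion.* For each type, take one function $\iota_{V'}$ for each component that occurs, together with $1$ minus their sum. Form all products that contain one factor of each type. There are polynomially many such products, and they are the indicator functions of a partition of $X(V)\cap V^\circ$.

On each part, every $u_{V'}$ has a known constant value. By (3), so do $f$ and $\nu$, at the points above $Y\setminus Y''$. Multiply each product by the corresponding value of $g(f)/\nu$, or by $0$ if that value of $\nu$ is $0$, and add. The result is a polynomial of bounded degree in the $u_{V'}$.

The sum of a monomial $u_{V'}u_{V''}\cdots$ over the points of $X(V)$ above $y$ is the counting function of $V'\times_VV''\times_V\cdots$. This is a bounded set, and its subgroup is a product of boundedly many of the given ones. Summing over all $V$, we obtain an expansion $\tilde g$ that equals $\mathbf 1_{Y'}\cdot g(f)$ outside $Y''$. Therefore
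$$\mathbf 1_{Y'}\cdot g(f)=\tilde g+\mathbf 1_{Y''}\cdot\bigl(\mathbf 1[\nu>0]\,g(f)-\tilde g\bigr).$$
The expression in parentheses is a polynomial-time function of $(f,\nu,\tilde g)$, and $Y''$ comes from carriers of lower rank. So the induction hypothesis expands the last term. When no carriers remain, that term is zero.

Finally, the number of rounds is bounded. Each round lowers the largest $\delta$, or else lowers the largest dimension among the carriers with that $\delta$. The first event happens boundedly often, and each time it happens the dimensions present are bounded. Each round costs a polynomial factor. ∎

### 5.4. The Proof of the Main Theorem

After splitting into cases according to which variables are zero, we may assume that all variables range over $\mathbb C^*$. We expand the indicator function of $\Theta$ by induction on the formula.

A polynomial equation is a single term with $G$ trivial. For $z'=z^{a_j}$, let $W$ copy $(z,z')$ into $G=(\mathbb C^*)^2$, and let $H$ be the graph of the power map. Boolean connectives are handled by sums and products.

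For a quantifier, let $D_y\subseteq\mathbb C^*$ be the set of $z$ that satisfy the inner formula. It is finite or cofinite, and $\chi(\mathbb C^*)=0$. Hence
$$D_y\ne\emptyset\iff\chi(D_y)\ne0\ \text{ or }\ 1\in D_y.$$
Both $\chi(D_y)$ and $\mathbf 1[1\in D_y]$ have expansions, so Proposition 3 expands the quantified formula. It also handles the quantifier "there exist infinitely many", because $D_y$ is infinite exactly when $\chi(D_y)<0$, or $\chi(D_y)=0$ and $1\in D_y$.

Integrating over all free variables and applying Proposition 1 gives $\chi(Z_\Theta)$. Moreover, $\dim Z_\Theta\ge r$ exactly when the projection of $Z_\Theta$ to some $r$ coordinates is dense. This is a sentence with $r$ quantifiers "there exist infinitely many", so we can decide it. This proves (1).

For (3), treat the $c_j$ as free variables and apply Proposition 2 to the final expansion. Each term then counts the points of a finite set, and Lemma 5 bounds their number.

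For (2), introduce a new coordinate for each term of $F$. The zero set becomes $W\cap H$, where $W$ is linear and $H$ is the graph of the monomial map. Let $W_0$ be the set of $x\in W$ that are isolated in $W\cap xH$. It is constructible. It also belongs to a fixed definable family, since near $x$ the coset $xH$ is $x\exp(\ker B)$, with the exponential restricted to a small ball.

Any constructible set in a fixed definable family, with named parameters, is bounded. Indeed, uniform finiteness bounds the number of isolated points in the linear sections of its closure, and hence the degree of that closure. We then apply induction to the closure minus the set, and name the equations by definable choice. So Proposition 1 computes $\chi(W_0\cap H)$, which is the number of isolated roots.

Suppose $F$ is $n\times n$ and has an isolated root. Then $W$ is smooth of dimension $\dim T$, and the multiplicity of an isolated root is the local degree of $\pi|_W$. This degree is the largest number of nearby points in a nearby fiber. It is therefore definable, and it is bounded by uniform finiteness. Its level sets are constructible, so the same argument counts the roots of each multiplicity.

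Finally, adjoin $r$ general affine linear equations, with coefficients taken from $\tau$. The number of isolated roots of the enlarged system is the degree of the $r$-dimensional part of the zero set of $F$. ∎
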